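\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.72,hscale=0.7]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\bP}{\mathbf P}
\newcommand{\hA}{\widehat A}
\newcommand{\hR}{\widehat R}
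\newcommand{\ess}{\mathrm{ess}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trace}{Trace}

\begin{document}

\title[The Frobenius structure theorem with arbitrary boundary]
{The Frobenius structure theorem for log Calabi-Yau varieties with arbitrary boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a smooth log Calabi-Yau variety which is affine, or has numerical log Kodaira dimension zero.
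We prove that the multilinear form given by naive counts of rational curves in $U$ is non-degenerate, and is the trace form of a unique commutative associative algebra.
Keel and Yu proved this for affine $U$ containing a torus.
Here no torus is needed, and the boundary need not be maximal.
More generally, among all smooth varieties with a log volume form, we characterize those for which the theorem holds.
The structure constants are non-negative integers, defined by colliding two marked points.
Non-degeneracy is proved modulo primes, using a congruence for two-point counts.
For affine $U$ the algebra is finitely generated, the theta basis gives a Frobenius splitting in almost every characteristic, and the generic fiber of the mirror family has rational singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statements of main results}

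We first describe the results informally, and then state them precisely.

To a smooth affine log Calabi-Yau variety $U$ containing an open algebraic torus, Keel and Yu \cite{KY} attached a multilinear form whose entries count rational curves through a general point of $U$.
Their Frobenius structure theorem says that this form is non-degenerate, and is the trace form of a unique algebra.
We prove the same for \emph{every} smooth affine log Calabi-Yau variety.
In particular the boundary need not be maximal: $U$ can be the complement of a smooth anticanonical divisor in a Fano manifold.
After completing the coefficient ring, we remove affineness as well.

When the boundary is not maximal, $U$ has no toric chart, even formally at infinity.
So neither the toric tails nor the toric degeneration of \cite{KY} are available.
We replace the former by a gauge-theoretic description of colliding marked points, and the latter by a Cartier operator in characteristic $p$.

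\medskip
We work over $\bbC$.
Let $U$ be a connected smooth quasi-projective variety of dimension $d\ge1$, and $U\subset Y$ a projective snc compactification with boundary $D=\sum_{i\in I}D_i$.
We fix a \emph{log volume form}, that is, a section $\omega\in H^0(Y,K_Y+D)$ without zeros on $U$.
The variety $U$ is \emph{log Calabi-Yau} if moreover $h^0(m(K_Y+D))=1$ for all $m\ge1$.

Let $\Sk(U,\bbZ)$ consist of $0$ and the positive integer multiples of the divisorial valuations of $\bbC(U)$ along which $\omega$ has a pole.
Let $D^\ess\subset D$ be the polar divisor of $\omega$.
A \emph{stratum} is a connected component of an intersection of components of $D^\ess$; we include $Y$ itself.
Each $P\in\Sk(U,\bbZ)$ is a monomial valuation, determined by its weights $w(P)=(P(D_i))_i\in\bbN^I$ and by its center $S_P$, which is a stratum.
We write $\dim\Sk(U)$ for the largest codimension of a stratum.
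The boundary is \emph{maximal} if this number is $d$.

A map $f$ from a smooth curve to $Y$ has \emph{contact} $P$ at a point $x$ if $f(x)\in S_P$ and $\ord_xf^*D_i=w_i(P)$ for all $i$.
Let $\NE(Y)\subset N_1(Y,\bbZ)$ be the monoid of effective curve classes, and $\Conf_n$ the space of $n$ distinct ordered points of $\bbA^1$.

\begin{definition}\label{def:eta}
Let $n\ge1$, $\bP=(P_1,\dots,P_n)\in\Sk(U,\bbZ)^n$ and $\beta\in\NE(Y)$.
Let $H(\bP,\beta)$ parametrize pairs $(x,f)$, where $x\in\Conf_n$, and $f\colon\bbP^1\to Y$ has class $\beta$, has contact $P_j$ at $x_j$, and sends all other points to $U$.
The \emph{naive count} $\eta(\bP,\beta)$ is the cardinality of the general fiber of
\[\Phi\colon H(\bP,\beta)\longrightarrow\Conf_n\times U,\qquad(x,f)\longmapsto(x,f(\infty)).\]
\end{definition}

This number is finite, and for $n\ge2$ it is the count of \cite[Definition 1.1]{KY}; see Section \ref{sec:generic}.

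Let $R=\bbZ[\NE(Y)]$, with monomials $t^\beta$, and let $A$ be the free $R$-module on symbols $\theta_P$, $P\in\Sk(U,\bbZ)$.
Let $\hR$ be the ring of all formal sums $\sum c_\beta t^\beta$ with $c_\beta\in\bbZ$.
Let $\hA$ be the module of formal sums $\sum c_{\beta,P}t^\beta\theta_P$ involving finitely many $P$ for each $\beta$.
Write $\Trace\colon\hA\to\hR$ for the coefficient of $\theta_0$.
The \emph{Frobenius forms} are the symmetric multilinear maps $\hA^n\to\hR$ defined termwise by
\[\br{\theta_{P_1},\dots,\theta_{P_n}}=\sum_\beta\eta(P_1,\dots,P_n,\beta)\,t^\beta.\]

Our only hypothesis is the following.
\begin{itemize}
\item[$(*)$] Each divisorial valuation $\nu$ along which $\omega$ has a pole appears as a boundary divisor $D'_\nu$ of some snc compactification $(Y',D')$ of $U$ such that $K_{Y'}+D'-\epsilon D'_\nu$ is not pseudoeffective for any $\epsilon>0$.
\end{itemize}

\begin{theorem}[Frobenius structure theorem]\label{thm:main}
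Suppose that $U$ is an affine log Calabi-Yau variety, or that $K_Y+D$ has numerical dimension zero, or more generally that $(*)$ holds.
\begin{enumerate}
\item For each $n\ge2$ the Frobenius form is non-degenerate: if $a\in\hA$ and $\br{a,\theta_{P_2},\dots,\theta_{P_n}}=0$ for all $P_2,\dots,P_n$, then $a=0$.
\item The module $\hA$ carries exactly one commutative associative $\hR$-algebra structure with unit $\theta_0$ for which
\[\br{a_1,\dots,a_n}=\Trace(a_1\cdots a_n)\quad\text{for all }n\ge2.\]
Its structure constants are non-negative integers.
\item For all but finitely many primes $p$, the forms remain non-degenerate on $\hA/p\hA$, and $\theta_P^p\equiv\theta_{pP}\pmod p$ for all $P$.
\end{enumerate}
Conversely, if $(*)$ fails then so does (1).
\end{theorem}

For affine $U$ the completion is unnecessary, and we obtain an algebraic mirror family.

\begin{theorem}\label{thm:affine}
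Let $U$ be any connected smooth affine log Calabi-Yau variety.
\begin{enumerate}
\item The module $A\subset\hA$ is a finitely generated $R$-subalgebra.
Thus Theorem \ref{thm:main} holds for $A$ over $R$.
\item The map $\Spec A\to\Spec R$ is flat, with fibers of dimension $\dim\Sk(U)$.
Its geometric fibers are Du Bois in characteristic zero, and Frobenius split in all but finitely many positive characteristics.
\item There is a nonzero $\Delta\in R$ with non-negative coefficients such that the geometric fibers over $\{\Delta\ne0\}\subset\Spec\bbZ[N_1(Y,\bbZ)]$ are integral, normal and Cohen-Macaulay.
They are strongly $F$-regular in positive characteristic, and have rational singularities in characteristic zero.
This applies in particular to the generic fiber, and to the fiber at $t=1$ in characteristic zero.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:history}
Theorem \ref{thm:main}(1-2) is the version with naive counts of a conjecture of Gross, Hacking and Keel \cite[\S0.4]{GHK}, who used log Gromov-Witten invariants.
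Keel and Yu \cite[Theorem 1.2]{KY} proved it for affine $U$ containing a torus, and conjectured that the torus is unnecessary.
Mandel \cite{M1} treated cluster varieties.

Without a torus, mirror algebras have been constructed in several ways.
Gross and Siebert \cite{GS} use punctured invariants, with no condition of maximality.
Johnston expressed the trace of their algebra through log Gromov-Witten invariants \cite{J2}, and compared these with naive counts for affine $U$ with maximal boundary \cite{J1}.
Keel, White and Yu \cite{KWY} count non-archimedean disks, for $U$ with maximal boundary and proper over an affine variety.
These papers do not prove non-degeneracy in the absence of a torus.
Budur \cite[Theorem 1.9]{Bu} recently proved it at $t=1$ when $D$ is anticanonical, maximal and supports an ample divisor, assuming that the mirror is smooth.

Our theorems concern naive counts only, and we do not compare them with virtual ones.
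For a log Calabi-Yau variety that is not affine, $(*)$ is predicted by the non-vanishing conjecture of the minimal model program; see Lemma \ref{lem:star}.
We do not claim that the fibers in Theorem \ref{thm:affine} are Gorenstein.
In the setting of \cite{KY} they are, and there Theorem \ref{thm:affine}(3) improves the singularities of the generic fiber from log canonical to canonical.
Some primes must be excluded in Theorem \ref{thm:main}(3); see Example \ref{ex:hypersurface}.
\end{remark}

\subsection{Structure constants}

We will write the product as
\begin{equation}\label{eq:product}
\theta_{P_1}\theta_{P_2}=\sum_{Q,\gamma}\chi(P_1,P_2,Q,\gamma)\,t^\gamma\theta_Q.
\end{equation}
To define $\chi$, take any curve $f$ through the generic point of $U$ with a point of contact $Q$.
Then count the families of class $[f]+\gamma$ that degenerate to $f$ as two points of contact $P_1$ and $P_2$ collide there.
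The main point is that the answer does not depend on $f$.

Collisions of formal loops are also the basis of Budur's product \cite{Bu}, and our independence statement is in the spirit of the Drinfeld-Grinberg-Kazhdan theorem \cite{Dr}.
Our proof lets automorphisms of the \emph{field of definition} of $f$, depending on the point of the curve, act as gauge transformations.
The statement then becomes a Birkhoff factorization.

\subsection{Reduction modulo primes}

The proof of non-degeneracy rests on the congruence
\begin{equation}\label{eq:congruence}
\eta(pP,Q,\beta)\equiv\eta(P,Q/p,\beta/p)\pmod p,
\end{equation}
valid for every prime $p$.
Here and below, a term containing $Q/p$ or $\beta/p$ is zero when the division is impossible.
The congruence makes the radical of the pairing modulo $p$ stable under the operator $\theta_P\mapsto\theta_{P/p}$.
We deduce that the radical is spanned by theta functions.
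This reduces non-degeneracy to the existence of one curve with each contact order.

For cluster varieties, the relation $\theta_P^p\equiv\theta_{pP}$ was predicted by Fock and Goncharov and proved by Mandel \cite[Theorem 4.2]{M2}.
Frobenius splittings were used to study the singularities of cluster algebras in \cite{BMRS}.

\subsection{Outline of the paper}

Section \ref{sec:generic} studies curves through the generic point and their limits.
Section \ref{sec:existence} shows that $(*)$ is equivalent to the existence of curves with every contact order.
It uses the recent theorem that a klt Fano variety has a free rational curve in its smooth locus.
Section \ref{sec:constants} defines the structure constants, and Section \ref{sec:straight} proves a vanishing statement for them.
The congruence \eqref{eq:congruence} is the subject of Section \ref{sec:congruence}.
Theorems \ref{thm:main} and \ref{thm:affine} are proved in Sections \ref{sec:nondegeneracy} and \ref{sec:family}.

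\section{Curves through the generic point}\label{sec:generic}

Here we reinterpret the naive counts over the function field of $U$.
The main result is Proposition \ref{prop:limit}: in a family of such curves, bubbles form only where marked points collide.
Condition $(*)$ is not used in this section.

Let $W$ be the zero divisor of $\omega$ as a section of $K_Y+D$.
Its components are those of $D$ outside $D^\ess$.
For a stratum $S$, let $\omega_S$ be the Poincar\'e residue of $\omega$, a nonzero rational top form on $S$, defined up to sign.

Let $K$ be an algebraic closure of $\bbC(U)$, and $u\in U(K)$ the tautological point.
Fix a transcendence basis $s_1,\dots,s_d$ of $K$ over $\bbC$, with dual derivations $\delta_1,\dots,\delta_d$.
These act coefficientwise on polynomials and power series over $K$.
Put $\cO=K\ps\lambda$, and let $z$ be the coordinate on $\bbP^1$.

\begin{definition}
An \emph{admissible curve} is a map $f\colon\bbP^1_K\to Y$ with $f(\infty)=u$ and $f^{-1}(D)\subset\bbA^1(\bbC)$.
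An \emph{admissible family} is a map $F\colon\bbP^1_{K\ls\lambda}\to Y$ with $F(\infty)=u$ and $F^{-1}(D)\subset\bbA^1(\bbC\ps\lambda)$.
We view $F$ as a rational map on the surface $\bbP^1_\cO$.
Its restriction to $\lambda=0$ is a map $\bbP^1_K\to Y$, called the \emph{limit} of $F$.
\end{definition}

Resolving the rational map shows that $[F]-[f]\in\NE(Y)$ for the limit $f$, and that this class is zero exactly when $F$ is regular on $\bbP^1_\cO$.

A derivation $\partial$ on the source of a map $f$ gives a section $\partial f$ of $f^*T_Y$.
If $\partial$ preserves the ideal of each $f^*D_i$, this is a section of $f^*T_Y(-\log D)$.
The next lemma restates facts from \cite[\S\S3, 8]{KY}.

\begin{lemma}\label{lem:frame}
Let $f$ be an admissible curve or family.
\begin{enumerate}
\item The sections $\delta_1f,\dots,\delta_df$ trivialize $f^*T_Y(-\log D)$, and $\omega(\delta_1f,\dots,\delta_df)$ is a constant in $K^*$.
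\item The map $f$ avoids $W$, so it has a contact order in $\Sk(U,\bbZ)$ at each point.
\item If $f^{-1}(D)$ has at most one point, then $f$ is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\delta_i$ kill the equations of the points of $f^{-1}(D)$.
So the $\delta_if$ are logarithmic, and $\omega(\delta_1f,\dots,\delta_df)$ is a regular function on $\bbP^1$.
Its value at $\infty$ is $\omega(\delta_1u,\dots,\delta_du)\in K^*$.
This gives (1) and (2).
For (3), write $\partial_zf=\sum a_i\delta_if$.
Each $a_i\,dz$ has at most one pole, which is simple, so it vanishes.
\end{proof}

\begin{lemma}\label{lem:deform}
Let $f$ be an admissible curve, and let $E_i\subset\bbP^1_\cO$ be relative effective Cartier divisors extending $f^*D_i$.
There is a unique morphism $F\colon\bbP^1_\cO\to Y$ extending $f$ with $F(\infty)=u$ and $F^*D_i=E_i$ for all $i$.
\end{lemma}
\begin{proof}
Local equations of the $D_i$ are part of \'etale coordinates, so a solution modulo $\lambda^m$ extends locally to a solution modulo $\lambda^{m+1}$.
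The local extensions form a torsor under $f^*T_Y(-\log D)(-\infty)\simeq\cO_{\bbP^1}(-1)^d$, which has no cohomology.
The resulting formal map is algebraic by Grothendieck's existence theorem.
\end{proof}

\begin{lemma}\label{lem:leading}
Let $f$ be an admissible curve with contact $Q$ at $0$.
Then $f(0)$ lies over the generic point of $S=S_Q$.
At that point, choose equations $y_1,\dots,y_r$ of the components of $D$, and units $y_{r+1},\dots,y_d$ restricting to a transcendence basis of $\bbC(S)$.
Let $c_i\in K^*$ be the leading coefficient of $f^*y_i\in K\ps z$.
Then $c_1,\dots,c_d$ are algebraically independent, and
\[u^*\omega=\pm\dlog c_1\wedge\dots\wedge\dlog c_r\wedge f(0)^*\omega_S\quad\text{in }\Omega^d_{K/\bbC}.\]
Moreover, the valuation $\ord_0\circ f^*$ of $\bbC(U)$ is $Q$.
\end{lemma}
\begin{proof}
The vectors $\delta_if(0)$ span the log tangent space, which surjects onto the tangent space of $S$.
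So $f(0)$ is generic in $S$.
Evaluated on $(\delta_1,\dots,\delta_d)$, the two sides of the formula give the values at $\infty$ and at $0$ of the constant function in Lemma \ref{lem:frame}(1).
So they are equal and nonzero, and the $c_i$ are independent.
Hence no initial form for the monomial valuation $Q$ vanishes at $(c_1,\dots,c_r)$, which is the last assertion.
\end{proof}

Thus admissible curves and their contact orders depend only on $U$.

\begin{proposition}\label{prop:limit}
Let $F$ be an admissible family with $F^{-1}(D)\subset\{x_1,\dots,x_n\}$.
Then $F$ is regular at each point of $\bbP^1_\cO$ lying on at most one of the sections $x_j$.
Consequently its limit $f$ is admissible, $f^{-1}(D)\subset\{x_1(0),\dots,x_n(0)\}$, and the contact order is preserved along every section that meets no other.
\end{proposition}
\begin{proof}
For a derivation $\partial$, write $\partial F=\sum a_i(\partial)\,\delta_iF$.
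By Cramer's rule and Lemma \ref{lem:frame}(1), $a_i(\partial)$ is a $K^*$-multiple of $\omega(\delta_1F,\dots,\partial F,\dots,\delta_dF)$.
The map $F$ is defined at each codimension one point of $\bbP^1_\cO$, and the $\delta_iF$ are logarithmic there, since $\delta_i$ kills $\lambda$ and $z-x_j$.
So $a_i(\partial)$ is regular at each codimension one point where $\partial F$ is logarithmic.

First consider the point $\infty$ of the special fiber, and put $y=1/z$.
Since $\partial_y\lambda=0$, the functions $a_i(\partial_y)$ are regular in codimension one near this point, hence regular.
For $g\in\bbC(U)$, the series $F^*g\in K\ls\lambda\ps y$ has constant term $g(u)\in K$ and satisfies
\[\partial_yF^*g=\sum a_i(\partial_y)\,\delta_iF^*g.\]
By induction, all of its coefficients lie in $\cO$.
So $F$ is regular at this point, and $f(\infty)=u$.
In particular, $F$ sends the generic point of the special fiber into $U$.

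Now take a point $z_0\in\bbA^1(K)$ of the special fiber lying on at most one $x_j$.
Let $x$ be that section, or $x=0$ if there is none, and put $\partial=\partial_\lambda+x'(\lambda)\partial_z$.
Since $\partial$ kills $z-x$, the section $\partial F$ is logarithmic in codimension one near $z_0$.
So the $a_i(\partial)$ are regular at $z_0$, and
\[\nabla=\partial-\sum a_i(\partial)\,\delta_i\]
is a derivation of the complete local ring $B$ at $z_0$.
It kills $F^*\bbC(Y)$, and $\nabla\lambda=1$.
By Zariski's lemma on derivations, $B=B_0\ps\lambda$ with $B_0=\ker\nabla$; the projection to $B_0$ is $b\mapsto\sum(-\lambda)^m\nabla^mb/m!$.
Hence $F^*\bbC(Y)\subset\Frac B_0$.
As $B_0\simeq B/\lambda$ is a discrete valuation ring and $Y$ is proper, $F$ is regular at $z_0$.

The consequences follow because, where $F$ is regular, $F^*D_i$ is a Cartier divisor without vertical component.
\end{proof}

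By Lemma \ref{lem:frame}(1), the fibers of $\Phi$ have zero tangent space at admissible curves and families.
So these fibers are finite, and the largest open set $O\subset\Conf_n\times U$ over which $\Phi$ is finite \'etale is dense.
It is stable under the affine group of $\bbA^1$.
For $n\ge2$, dividing by this group identifies Definition \ref{def:eta} with that of \cite{KY}.

Call an arc $x\in\bbC[\lambda]^n$ \emph{general} if $\{x(\lambda_0)\}\times U$ meets $O$ for some $\lambda_0\in\bbC$.
Then $(x,u)$ is a $K\ls\lambda$-point of $O$.
So, after replacing $\lambda$ by $\lambda^e$ for sufficiently divisible $e$, there are exactly $\eta(\bP,\beta)$ admissible families of class $\beta$ with contact $P_j$ at $x_j$ and no other contact.

\begin{corollary}\label{cor:count}
For every $x\in\Conf_n(\bbC)$, there are exactly $\eta(\bP,\beta)$ admissible curves of class $\beta$ with contact $P_j$ at $x_j$ and no other contact.
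Moreover,
\[\br{a_1,\dots,a_n,\theta_0}=\br{a_1,\dots,a_n}\quad\text{and}\quad\br a=\Trace(a).\]
\end{corollary}
\begin{proof}
Take a general arc through $x$.
By Proposition \ref{prop:limit} and Lemma \ref{lem:deform}, passing to the limit is a bijection from admissible families to admissible curves.
The first formula is now clear, and the second is Lemma \ref{lem:frame}(3).
\end{proof}

\section{Existence of curves}\label{sec:existence}

This section explains condition $(*)$.
Let $D_\nu$ be a component of $D^\ess$, with valuation $\nu$.

\begin{proposition}\label{prop:existence}
The following are equivalent.
\begin{enumerate}
\item The divisor $K_Y+D-\epsilon D_\nu$ is not pseudoeffective for any $\epsilon>0$.
\item For each $m\ge1$ there are $Q$ and $\beta$ with $\eta(m\nu,Q,\beta)\ne0$.
\item Some count $\eta(\nu,P_2,\dots,P_n,\beta)$ is nonzero.
\end{enumerate}
\end{proposition}

We use the following theorem; see also \cite[Corollary 6.2]{CT}, and \cite{LT} for Fano orbifolds.

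\begin{theorem}[{Z.~Xu \cite[Theorem 1.1]{Xu}}]\label{thm:xu}
The smooth locus of a positive-dimensional complex klt Fano variety contains a free rational curve.
\end{theorem}

The use of the ACC theorems in the next proof follows \cite[\S8]{DHP}.

\begin{lemma}\label{lem:free}
Under Proposition \ref{prop:existence}(1), there is a free rational curve in $Y$ which avoids $W$ and has positive degree on $D_\nu$.
\end{lemma}
\begin{proof}
Fix a small rational $\epsilon>0$.
Choose a general ample $\bbQ$-divisor $\Gamma\ge0$, so small that $(Y,D-\epsilon D_\nu+\Gamma)$ is dlt and its log canonical divisor is not pseudoeffective.
This boundary is $\bbQ$-linearly equivalent to a klt one.
By \cite[Corollary 1.3.3]{BCHM}, a minimal model program for the pair ends with a Mori fiber space $X\to Z$.
We keep the same names for the images of divisors on $X$.
Then $X$ is $\bbQ$-factorial, $(X,D-\epsilon D_\nu)$ is log canonical, and the general fiber is a klt Fano variety.

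Let $\ell$ be a general complete intersection curve in a general fiber.
We have $(W-\epsilon D_\nu+\Gamma)\cdot\ell<0$, while $W\cdot\ell\ge0$ and $\Gamma\cdot\ell\ge0$.
So $D_\nu\cdot\ell>0$, and $W\cdot\ell=\epsilon'D_\nu\cdot\ell$ with $0\le\epsilon'<\epsilon$.
By the ACC for log canonical thresholds \cite[Theorem 1.1]{HMX}, $(X,D)$ is log canonical when $\epsilon$ is small.
The general fiber, with the restriction of $D-\epsilon'D_\nu$, is then a numerically trivial log canonical pair.
By the global ACC \cite[Theorem 1.5]{HMX}, the coefficients $1-\epsilon'$ so obtained cannot increase strictly to $1$.
Thus $W\cdot\ell=0$ for small $\epsilon$.

Theorem \ref{thm:xu} gives a free rational curve in the smooth locus of a general fiber.
It is free in the smooth locus of $X$, and its class is proportional to $\ell$.
The map $X\dashrightarrow Y$ is an open embedding outside a subset of codimension at least two, which a general deformation of the curve avoids \cite[II.3.7]{Ko}.
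This deformation is the required curve.
\end{proof}

\begin{remark}
If $W=0$, Theorem \ref{thm:xu} is not needed.
Indeed, $X\to Z$ has rationally connected general fiber and $D_\nu$ dominates $Z$.
So $D_\nu$ meets the general fiber of the maximal rationally connected fibration of $Y$.
That fiber is smooth and projective, and we take a very free curve in it joining a general point to $D_\nu$.
\end{remark}

\begin{lemma}\label{lem:dominant}
If a free rational curve avoids $W$ and has positive degree on $D_\nu$, then Proposition \ref{prop:existence}(3) holds.
\end{lemma}
\begin{proof}
Let $\beta$ be the class of the curve, and $n=D\cdot\beta=-K_Y\cdot\beta$.
A general deformation meets $D$ transversally at $n$ points of $\bbA^1$.
Ordering them gives a smooth variety $H$ of dimension $n+d$, \'etale over $\Hom(\bbP^1,Y)$.
We must show that $H\to\Conf_n\times U$ is dominant.

Let $M$ be a component of the fiber of $H\to\Conf_n$ through a very general point.
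It is smooth, of dimension at least $d$.
For an unmarked $z\in\bbP^1$, let $e_z\colon M\to U$ be the evaluation, and let $Z_z$ be a resolution of the closure of its image in $U$.
Let $j=\dim Z_z$ for general $z$.

As $M$ and $z$ vary, the $Z_z$ sweep out $U$.
Cut the parameter space by general hyperplanes, so that the total space of the family becomes generically finite over $U$.
Pulling back $\omega$ and applying adjunction, we see that a general $Z_z$ carries a nonzero $j$-form with logarithmic poles at infinity.

Let $V_z\ne0$ be the space of pullbacks to $M$ of such forms.
Resolve $M\dashrightarrow Z_z$ by a proper modification of $M$.
Pullback followed by the Gysin map is a morphism of mixed Hodge structures $H^j(Z_z)\to H^j(M)$.
By \cite{De}, $F^jH^j$ of a smooth variety is its space of logarithmic $j$-forms, and morphisms are strict for $F$.
So $V_z$ is the intersection of $F^jH^j(M)$ with a subspace defined over $\bbQ$.
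There are only countably many of these.
Hence one nonzero form $\alpha$ lies in $V_z$ for infinitely many $z$.

At a very general $f\in M$, the kernel of $\alpha$ therefore equals $\ker de_z$ for infinitely many $z$.
A vector in this kernel is a section of $f^*T_Y$ with infinitely many zeros, so it vanishes.
Thus $d\le\dim M=j\le d$.
It follows that $H\to\Conf_n$ and $e_z$ are dominant.
Then $f^*T_Y(-\log D)$ is generically generated by the $d$-dimensional space $T_fM$ and has degree zero, so $T_fM$ trivializes it.
Hence $e_\infty$ is dominant too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:existence}]
The two lemmas give (1)$\Rightarrow$(3), and (2)$\Rightarrow$(3) is trivial.
Assume (3).
The curves counted cover $U$, avoid $W$ and meet $D_\nu$.
They have negative degree on $W-\epsilon D_\nu$, which gives (1).
Next take an admissible family over a general arc $(1,\lambda^ex_2,\dots,\lambda^ex_n)$.
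By Proposition \ref{prop:limit}, its limit has contact $\nu$ at $1$, some contact $Q$ at $0$, and no other.
Composing with the cyclic cover of degree $m$ branched at $0$ and $1$, and applying Corollary \ref{cor:count}, we obtain (2).
\end{proof}

Conditions (2) and (3) do not depend on $Y$.
So $(*)$ holds if and only if each $\theta_P$ pairs non-trivially with some $\theta_Q$.
If $(*)$ fails for $\nu$, then $\theta_\nu$ lies in the kernel of every Frobenius form.
This proves the converse in Theorem \ref{thm:main}.

\begin{lemma}\label{lem:star}
Condition $(*)$ holds if $U$ is an affine log Calabi-Yau variety, or if $K_Y+D$ has numerical dimension zero.
\end{lemma}
\begin{proof}
Both hypotheses are independent of $Y$, so we may assume that $\nu$ is a divisor on $Y$.
Suppose that $K_Y+D-\epsilon D_\nu\sim_\bbQ W-\epsilon D_\nu$ is pseudoeffective for some small rational $\epsilon>0$.

If $U$ is affine, we may also assume that $D$ is the support of an effective ample divisor $L$ \cite[Lemma 19.2]{KY}.
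For small $\epsilon'>0$, the boundary $(D-\epsilon D_\nu-\epsilon'L)+\epsilon'L$ is $\bbQ$-linearly equivalent to a big klt boundary.
By non-vanishing \cite[Theorem D]{BCHM}, $W-\epsilon D_\nu$ is $\bbQ$-linearly equivalent to an effective divisor.
Since $D_\nu\not\subset W$, some $|mW|$ has two members, a contradiction.

In the second case, $W$ equals the negative part $N_\sigma(W)$ of its divisorial Zariski decomposition \cite[V.1.12]{Na}.
Subadditivity gives $W\le N_\sigma(W-\epsilon D_\nu)+\epsilon D_\nu$, hence $W\le N_\sigma(W-\epsilon D_\nu)$.
Then $-\epsilon D_\nu$ is pseudoeffective, which is absurd.
\end{proof}

We assume $(*)$ for the rest of the paper.

\section{Structure constants}\label{sec:constants}

We now define $\chi$, and show that it describes the collision of two marked points in any naive count.
Commutativity and associativity will be deduced from non-degeneracy in Section \ref{sec:nondegeneracy}.

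Fix $P_1,P_2,Q\in\Sk(U,\bbZ)$, $\gamma\in\NE(Y)$ and $e\ge1$.
Let $f$ be an admissible curve with contact $Q$ at $0$; one exists by Proposition \ref{prop:existence}.
A \emph{lift} of $f$ is an admissible family of class $[f]+\gamma$ with limit $f$, which has contact $P_1$ at $\lambda^e$, contact $P_2$ at $0$, the same contact as $f$ at the points of $f^{-1}(D)\setminus\{0\}$, and no other contact.

\begin{proposition}\label{prop:local}
The number of lifts is independent of $f$.
\end{proposition}
\begin{proof}
Put $B=K\ps{z,\lambda}$.
A \emph{local lift} is a morphism $\varphi$ from the punctured spectrum of $B$ to $Y$ with the following properties.
It restricts to the germ of $f$ on $\lambda=0$.
It has contact $P_1$ along $z=\lambda^e$, contact $P_2$ along $z=0$, and no other contact.
Finally, on a resolution of $\varphi$, the exceptional part of the divisor of $\lambda$ maps to a curve of class $\gamma$.
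A local lift is determined by the point of $Y(K\ls z\ps\lambda)$ obtained by completing along $\lambda=0$.
By Proposition \ref{prop:limit}, a lift is regular away from the origin, so it gives a local lift.

\emph{Step 1: gauge groups.}
For $a\in(\lambda K\ls z\ps\lambda)^d$, let
\[g_a=\sum_{m\in\bbN^d}\frac{a^m\delta^m}{m!}.\]
This is the automorphism $s_i\mapsto s_i+a_i$ of the ring $K\ls z\ps\lambda$.
It fixes $\bbC$, $z$ and $\lambda$, and $g_ag_b=g_{a+g_a(b)}$.
The $g_a$ form a group $G$.
Let $G_+$ and $G_-$ be the subgroups where the $a_i$ lie in $\lambda B$ and in $\lambda z^{-1}K[z^{-1}]\ps\lambda$ respectively.
We have three facts.
\begin{itemize}
\item[(a)] $G=G_+G_-$ and $G_+\cap G_-=1$.
\item[(b)] $G$ acts simply transitively on the points of $Y(K\ls z\ps\lambda)$ reducing to $f$.
\item[(c)] $G_-$ acts transitively on the maps $\Spf K[z^{-1}]\ps\lambda\to Y$ which reduce to $f$, send $\infty$ to $u$, and pull back each $D_i$ to the same divisor as $f$.
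\end{itemize}
All three are proved order by order in $\lambda$.
For (a), use $K\ls z=K\ps z\oplus z^{-1}K[z^{-1}]$.
For (b) and (c), two maps that agree modulo $\lambda^m$ differ at the next order by a section of $f^*T_Y(-\log D)$, which in case (c) vanishes at $\infty$.
By Lemma \ref{lem:frame}, this section is uniquely of the form $\sum a_i\delta_if$, and $g_{\lambda^ma}$ removes the difference.

\emph{Step 2: lifts correspond bijectively to $G_+$-orbits of local lifts.}
The group $G_+$ acts on local lifts.
It preserves their class, which is determined by the degrees on the exceptional curves of line bundles pulled back from $Y$.

Suppose that two lifts satisfy $F'=g_+F$ locally, with $g_+\in G_+$.
By (c), $F'=g_-F$ with $g_-\in G_-$.
By (b) and (a), $g_+=g_-=1$.
This proves injectivity.

Conversely, by (a) and (b), each orbit contains a local lift $\varphi$ equal to $g_-f$ in $Y(K\ls z\ps\lambda)$ for some $g_-\in G_-$.
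Embed $Y$ in a projective space.
Write $\varphi=(\varphi_i)$ with $\varphi_i\in B$ coprime, and $g_-f=(\psi_i)$ with the $\psi_i$ generating the unit ideal of $K[z^{-1}]\ps\lambda$.
Then $\varphi_i=v\psi_i$ for a unit $v\in K\ls z\ps\lambda$.
Factor $v=z^mv_+v_-$ with $v_+\in B^*$ and $v_-\in1+\lambda K[z^{-1}]\ps\lambda$.
The elements
\[\varphi_i/v_+=z^mv_-\psi_i\in K\ps z\ps\lambda\cap z^mK[z^{-1}]\ps\lambda\]
are polynomials in $z$ of degree at most $m$ over $\cO$.
They define a rational map $\bbP^1_\cO\dashrightarrow Y$, which is $\varphi$ at the origin and $g_-f$ along the rest of the special fiber.
Every horizontal divisor meets the special fiber, so this map has the required contact orders.
It is therefore a lift.

\emph{Step 3: all germs are equivalent.}
Let $f'$ be another admissible curve with contact $Q$ at $0$, with leading coefficients $c'_i$ as in Lemma \ref{lem:leading}.
By that lemma, $K$ is an algebraic closure of the purely transcendental extension $\bbC(S_Q)(c_1,\dots,c_r)$ of $\bbC(S_Q)$, and likewise for $f'$.
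So an automorphism of $K$ over $\bbC$ takes $f(0)$ to $f'(0)$ and each $c_i$ to $c'_i$.
The matrix $(\delta_jc'_i/c'_i)$ is invertible.
Working order by order in $z$, we find a further substitution $s_j\mapsto s_j+a_j$, with $a_j\in zK\ps z$, which makes all the pullbacks of the $y_i$ agree.
Since the $y_i$ are \'etale coordinates, we obtain an automorphism $\sigma$ of $K\ps z$ over $\bbC\ps z$ taking the germ of $f$ to that of $f'$.

Extend $\sigma$ to $B$ by fixing $\lambda$.
It takes local lifts of $f$ bijectively to local lifts of $f'$.
An automorphism of $B$ over $\bbC\ps{z,\lambda}$ which is trivial modulo $\lambda$ is determined by the images of the $s_i$, so $G_+$ is the group of all such automorphisms.
Hence $\sigma$ normalizes $G_+$, and Step 2 finishes the proof.
\end{proof}

\begin{definition}
The \emph{structure constant} $\chi(P_1,P_2,Q,\gamma)$ is the number of lifts for sufficiently divisible $e$.
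\end{definition}

The number stabilizes because lifts are points of a finite fiber of $\Phi$.
Put $w(\gamma)=(D_i\cdot\gamma)_i$.
Intersecting a lift and its limit with the $D_i$ gives
\begin{equation}\label{eq:weights}
\chi(P_1,P_2,Q,\gamma)\ne0\quad\Longrightarrow\quad w(P_1)+w(P_2)=w(Q)+w(\gamma).
\end{equation}
So finitely many $Q$ occur for given $P_1,P_2,\gamma$, and \eqref{eq:product} defines a bilinear product on $\hA$.

\begin{corollary}\label{cor:collision}
For $n\ge2$ we have $\br{a_1,a_2,a_3,\dots,a_n}=\br{a_1a_2,a_3,\dots,a_n}$.
\end{corollary}
\begin{proof}
For general $x_3,\dots,x_n\in\bbC$, the arc $(\lambda^e,0,x_3,\dots,x_n)$ is general.
Sort the admissible families over it by their limits.
Propositions \ref{prop:limit} and \ref{prop:local} and Corollary \ref{cor:count} give
\[\eta(P_1,\dots,P_n,\beta)=\sum_{Q,\gamma}\chi(P_1,P_2,Q,\gamma)\,\eta(Q,P_3,\dots,P_n,\beta-\gamma).\qedhere\]
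\end{proof}

\begin{lemma}\label{lem:classzero}
We have $\chi(P_1,P_2,Q,0)=1$ if $w(Q)=w(P_1)+w(P_2)$ and $S_Q\subset S_{P_1}\cap S_{P_2}$.
Otherwise $\chi(P_1,P_2,Q,0)=0$.
\end{lemma}
\begin{proof}
A lift with $\gamma=0$ is regular on $\bbP^1_\cO$.
So the generic point $f(0)$ of $S_Q$ lies in $S_{P_1}\cap S_{P_2}$, and the conditions are necessary.
When they hold, Lemma \ref{lem:deform} gives exactly one regular lift.
\end{proof}

\section{Multiplication by a distant theta function}\label{sec:straight}

The result of this section lets us recover the coefficient of $\theta_Q$ in $a$ as the coefficient of $\theta_{(N+1)Q}$ in $a\theta_{NQ}$, for large $N$.
In tropical language, a leg of large weight that starts on the ray through $Q$ and ends parallel to it cannot bend.
We have no wall structure, and use the residue theorem instead.

\begin{proposition}\label{prop:straight}
Fix $P,Q\in\Sk(U,\bbZ)$ with $Q\ne0$, and $\gamma\in\NE(Y)$.
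For all sufficiently large $N$ and all $Q'$,
\[\chi(P,NQ,(N+1)Q',\gamma)\ne0\quad\Longrightarrow\quad P=Q=Q'.\]
\end{proposition}

\begin{proof}
Put $q=w(Q)$.
By \eqref{eq:weights}, $w(P)-q-w(\gamma)=(N+1)(w(Q')-q)$.
So $w(Q')=q$ for large $N$.
Let $F$ be a lift contributing to the structure constant, with limit $f$.

\emph{Step 1: the tree.}
The family $F$ is defined over a finite extension of $\bbC(U)(\lambda)$, on which the $\lambda$-adic valuation is divisorial.
Enlarge this field, apply semistable reduction over the origin of $\bbP^1_\cO$, and spread out.
We obtain a smooth variety $T$ with a smooth divisor $T_0$, and a semistable family $\cC\to T$ with smooth total space, isomorphic to $\bbP^1\times T$ away from $\{0\}\times T_0$.
On $\cC$, the map $F$ is a morphism and the marked points are disjoint sections.
Let $\partial\cC$ be the union of these sections and the preimage of $T_0$.
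It contains $F^{-1}(D)$.

Let $C=\bigcup C_v$ be the fiber over a general point of $T_0$.
Its dual graph is a tree, rooted at the component carrying $f$.
The root has one neighbor, and the other components have total class $\gamma$.
Let $x_1,x_2\in C$ be the marked points with contact $P$ and $NQ$.
The \emph{spine} is the union of the paths from the root to $x_1$ and $x_2$, and $b$ is the vertex where these paths part.
The branches off the spine are \emph{twigs}; they contain no marked point.

Let $h(v)\in\bbN^I$ record the multiplicities of the $F^*D_i$ along the divisor of $\cC$ corresponding to $C_v$.
It vanishes at the root.
The \emph{slope} at $v$ of an edge $vv'$ is $h(v')-h(v)$, and the slope of a marked point is the weight vector of its contact order.
The edge leaving the root has slope $(N+1)q$.
Computing $F^*D_i\cdot C_v$ gives
\begin{equation}\label{eq:balancing}
\text{the sum of the slopes at }v\text{ equals }w(F_*C_v).
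\end{equation}

\emph{Step 2: conservation laws.}
Let $E$ be the fiber of $\Omega^1_T(\log T_0)$ under $C$, and $\omega_C^{\log}$ the dualizing sheaf of $C$ twisted by the marked points.
There are exact sequences
\[0\to\cO_C\otimes\textstyle\bigwedge^mE\to\Omega^m_\cC(\log\partial\cC)|_C\xrightarrow{\ \alpha\mapsto\alpha^\flat\ }\omega_C^{\log}\otimes\bigwedge^{m-1}E\to0.\]
A vector $a\in\bbQ^I$ defines the log tangent vector $\sum a_iy_i\partial_{y_i}$ at each point of $\bigcap_{a_i\ne0}D_i$, independently of the local coordinates.
So the contraction $\iota_a\omega$ is defined there.

At a node or marked point of $C_v$, with local coordinate $\zeta$, the residue of $\alpha^\flat$ is the contraction of $\alpha$ with the vertical log vector $\zeta\partial_\zeta$.
The log differential $dF$ sends this vector to the slope.
A section of $\omega_C^{\log}$ vanishes on every twig.
Applying this to $(F^*\omega)^\flat$, we obtain
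\begin{equation}\label{eq:flux}
F^*\iota_s\omega=0\quad\text{at a node where a twig leaves the spine with slope }s.
\end{equation}

A \emph{variation} is a function $a$ from the vertices to $\bbQ^I$ such that $\supp a(v)\subset\supp h(v)$, and $a(v')-a(v)$ is a rational multiple of $h(v')-h(v)$ for each edge $vv'$.
For example, $h$ is a variation.
Given a variation, the forms $(F^*\iota_{a(v)}\omega)^\flat$ on the $C_v$ glue to a section $\sigma_a$ of $\omega_C^{\log}\otimes\bigwedge^{d-2}E$.
Indeed, the two residues at an edge of slope $s$ add up to $F^*\iota_s\iota_{a(v)-a(v')}\omega=0$.
The section $\sigma_a$ vanishes on the twigs, and on the root, where $a=0$.

\begin{claim}\label{claim:radial}
Let $v$ be a vertex of the spine.
Suppose that $a(v)$ is a nonzero multiple of $q$, that $\sigma_a$ vanishes on $C_v$, and that $F^*\iota_q\omega$ is nonzero at one point of $C_v$.
Then $F^*\iota_q\omega$ is nowhere zero on $C_v$, and $F$ contracts $C_v$.
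The slopes at $v$ add up to zero, and those leading to twigs are zero.
\end{claim}

Indeed, $(F^*\iota_q\omega)^\flat=0$ on $C_v$, so $F^*\iota_q\omega$ is a nonzero constant in $\bigwedge^{d-1}E$.
At each point of $C_v$, therefore, $\iota_q\omega$ is a volume form on $T_Y(-\log D)/\bbC q$, and $dF$ surjects onto this quotient.
Vertical vectors contract $F^*\iota_q\omega$ to zero, so $dF$ sends them into $\bbC q$.
Since $q$ maps to zero in $T_Y$, the component is contracted.
All slopes at $v$ are multiples of $q$, and \eqref{eq:balancing} and \eqref{eq:flux} prove the claim.

\emph{Step 3: from the root to $b$.}
By Lemma \ref{lem:frame}, $dF$ is surjective and $\omega$ is nonzero along the root.
So $F^*\iota_q\omega\ne0$ at the node of the root.
The section $\sigma_h$ vanishes on each component strictly between the root and $b$, since inductively it has at most one pole there.
Apply Claim \ref{claim:radial} to these components in turn, with $a=h$.
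We find that the slope is $(N+1)q$ all the way to $b$, and that $F^*\iota_q\omega\ne0$ at the node through which we enter $C_b$.
In particular $h(b)=cq$ with $c>0$.

\emph{Step 4: a variation which is constant from $b$ to $x_2$.}
Direct the edges away from the root.
By \eqref{eq:balancing}, the slope of an edge is the total weight of the marked points beyond it, minus $w(\gamma')$, where $\gamma'$ is the class of the part of $C$ beyond it.
Both $\gamma'$ and $\gamma-\gamma'$ are effective, so $\gamma'$ lies in a finite set independent of $N$.
Hence the slopes in twigs are bounded, and the slopes from $b$ to $x_2$ are $Nq+O(1)$.
If $v$ lies on this path at distance $m$ from $b$, then
\begin{equation}\label{eq:direction}
\frac{h(v)}{c+mN}=q+O(1/N),
\end{equation}
with a constant depending only on $\gamma$.

Consider a twig at such a vertex $v$, together with $v$.
Delete its branches that are entirely contracted by $F$; they have slope zero.
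Then suppress the contracted two-valent vertices, across which the slope does not change.
The number of non-contracted components is bounded in terms of $\gamma$, so the resulting tree has a bounded number of vertices.
Label its edges by their slopes, and its vertices by the supports of $h$.
There are finitely many such labeled trees, independently of $N$.

The variations on this tree form a vector space which depends only on the labels.
Each extends to the original twig, by linear interpolation over the suppressed vertices and constantly over the deleted branches.
The support condition is preserved, because $h$ is non-negative and affine along each suppressed chain.
The values of these variations at $v$ form a subspace of $\bbQ^I$ which contains $h(v)$ and belongs to a fixed finite list.
By \eqref{eq:direction}, for large $N$ this subspace contains $q$, and also $\supp q\subset\supp h(v)$.

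Thus there is a variation $a$ on the whole tree which equals $cq$ on the path from $b$ to $x_2$, and equals $h$ outside the branch of $b$ containing $x_2$.

\emph{Step 5: conclusion.}
The residue of $\sigma_a$ at $x_2$ is $F^*\iota_{Nq}\iota_{cq}\omega=0$.
As $\sigma_a$ vanishes on the root, it has a residue at no marked point except possibly $x_1$.
Since $C$ has genus zero, $\sigma_a=0$.

Apply Claim \ref{claim:radial} at $b$, and then along the path to $x_2$.
The slope along that path is constant, hence equal to $Nq$.
So the slope from $b$ toward $x_1$ is $q$.
Inductively, $a=h$ remains a positive multiple of $q$ on the path to $x_1$, and the claim shows that the slope remains $q$.
Therefore $w(P)=q$.
Moreover, the whole spine beyond the root is contracted to one point, which lies in $S_P\cap S_Q\cap S_{Q'}$.
These strata are connected components of the same intersection, so they coincide, and $P=Q=Q'$.
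\end{proof}

\section{A congruence for two-point counts}\label{sec:congruence}

We prove \eqref{eq:congruence}.
On a family of twice punctured curves, the pullback of $\omega$ is divisible by the contact order.
To deduce that the degree of the family is divisible too, we need an integral structure on top forms.

Let $L/\bbC$ be a finitely generated field of transcendence degree $m$.
Let $\Lambda(L)\subset\Omega^m_{L/\bbC}$ be the subgroup generated by the forms
\begin{equation}\label{eq:generators}
\Tr_{L'/L}(\dlog\xi_1\wedge\dots\wedge\dlog\xi_j\wedge\rho^*\omega_S).
\end{equation}
Here $L'/L$ is finite, $\xi_i\in L'^*$, $S$ is a stratum of dimension $m-j$, and $\rho\colon\Spec L'\to S$ is dominant.

\begin{lemma}\label{lem:integral}
If $c\in\bbQ$ and $c\,\omega\in\Lambda(\bbC(Y))$, then $c\in\bbZ$.
\end{lemma}
\begin{proof}
We first show that a form in $\Lambda(L)$ has at most a simple pole at any divisorial valuation $v$ of $L$, with residue in $\Lambda(\kappa(v))$.
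For forms with simple poles, $\Res_v\circ\Tr=\sum_{v'|v}\Tr\circ\Res_{v'}$.
So it suffices to treat \eqref{eq:generators} with $L'=L$.

Let $S'\subset S$ be the smallest stratum containing the center of $v$ on $S$, with local equations $y_1,\dots,y_l$.
Near that center,
\[\omega_S=\dlog y_1\wedge\dots\wedge\dlog y_l\wedge\alpha,\]
where $\alpha$ is regular and restricts to $\pm\omega_{S'}$.
Write each $\xi_i$ and $\rho^*y_i$ as a unit times a power of a uniformizer.
Then the pole is at most simple.
The residue is an integer combination of products of logarithmic differentials with the pullback of $\omega_{S'}$ to $\kappa(v)$.
This pullback vanishes unless the center is the generic point of $S'$.
So the residue lies in $\Lambda(\kappa(v))$.

Now let $S_1,\dots,S_k$ be the strata of the smallest dimension $m$.
They are smooth and projective, and each $\omega_{S_a}$ is a nonzero holomorphic form.
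Taking iterated residues gives $c\,\omega_{S_a}\in\Lambda(\bbC(S_a))$.
By minimality, the generators \eqref{eq:generators} of this group have $j=0$ and $S=S_b$ for some $b$.
Such a generator is the image of $\omega_{S_b}$ under an algebraic correspondence from $S_b$ to $S_a$, and correspondences act on integral cohomology.
Therefore the nonzero vector $([\omega_{S_a}])_a\in\bigoplus_aH^m(S_a,\bbC)$ is an eigenvector, with eigenvalue $c$, of an endomorphism of $\bigoplus_aH^m(S_a,\bbZ)$.
Thus $c$ is an algebraic integer.
\end{proof}

\begin{proposition}\label{prop:congruence}
The congruence \eqref{eq:congruence} holds for every prime $p$ and all $P,Q,\beta$.
\end{proposition}
\begin{proof}
The case $P=0$ follows from Corollary \ref{cor:count}, so let $P\ne0$.
After a change of coordinate, $\eta(pP,Q,\beta)$ counts maps $f\colon\bbP^1_K\to Y$ with $f(1)=u$, contact $pP$ at $0$, and contact $Q$ at $\infty$.
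Those of the form $g(z^p)$ are counted by $\eta(P,Q/p,\beta/p)$.
It suffices to show that any other $f$ has a Galois orbit of size divisible by $p$.

That size is $[L:\bbC(U)]$, where $L\subset K$ is the field of definition of $f$.
The field $L$ is the function field of a component of the space of maps with the given contact at $0$ and $\infty$.
Rescaling $z$ gives a non-trivial action of $\bbC^*$ on this component.
Its kernel is $\mu_e$ with $p\nmid e$, because $f$ does not factor through $z^p$.
The field of invariants $L_0$ has transcendence degree $d-1$, and there is a semi-invariant $\xi\in L^*$ of weight $e$.

Apply Lemma \ref{lem:leading} at $0$.
The point $f(0)$ is defined over $L_0$.
For $i\le r$, the coefficient $c_i$ is a semi-invariant whose weight is the corresponding entry of $w(pP)$.
So $c_i=\xi^{m_i}c'_i$ with $c'_i\in L_0$ and $p\mid m_i$.
Substitute this in
\[u^*\omega=\pm\dlog c_1\wedge\dots\wedge\dlog c_r\wedge f(0)^*\omega_{S_P}\]
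and expand.
The term without $\dlog\xi$ is a $d$-form on $L_0$, so it vanishes.
Each other term has a factor $m_i$.
Thus $u^*\omega\in p\Lambda(L)$.
Taking the trace gives $[L:\bbC(U)]\,\omega\in p\Lambda(\bbC(U))$, and Lemma \ref{lem:integral} concludes the proof.
\end{proof}

\section{Non-degeneracy and associativity}\label{sec:nondegeneracy}

We combine the preceding sections to prove Theorem \ref{thm:main}.
The argument takes place over a power series ring in characteristic $p$.

Call $P$ \emph{reduced} if all of its weights are $0$ or $1$.
There is one reduced $P$ for each stratum.
By Proposition \ref{prop:existence} we can choose $P^*$ with $\br{\theta_P,\theta_{P^*}}\ne0$.
Put
\[\Delta=\prod_{P\text{ reduced}}\br{\theta_P,\theta_{P^*}}\in\hR.\]
This element is nonzero and has non-negative coefficients.

Fix an ample divisor $L$ on $Y$, a perfect field $\kappa$ of characteristic $p$, and a homomorphism $c\colon N_1(Y,\bbZ)\to\kappa^*$.
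Map $\hR$ to $\kappa\ps\tau$ by $t^\beta\mapsto c(\beta)\tau^{L\cdot\beta}$.
Let $\hA_c$ be the $\tau$-adic completion of $\bigoplus_P\kappa\ps\tau\,\theta_P$.
It inherits the product and the Frobenius forms.

\begin{proposition}\label{prop:radical}
The radical $J$ of the bilinear form on $\hA_c$ is the closed span of the theta functions that it contains.
If the image of $\Delta$ in $\kappa\ps\tau$ is nonzero, then $J=0$.
\end{proposition}
\begin{proof}
The submodule $J$ is closed, and $\tau a\in J$ implies $a\in J$.
If $a\in J$ then $ab\in J$ for all $b$, since Corollary \ref{cor:collision} and symmetry give $\br{ab,b'}=\br{a,b,b'}=\br{bb',a}=0$.

Define Cartier operators on $\kappa\ps\tau$ and on $\hA_c$ by
\[\Psi\Big(\sum b_m\tau^m\Big)=\sum b_{pm}^{1/p}\tau^m,\qquad\Psi\Big(\sum a_P\theta_P\Big)=\sum\Psi(a_{pP})\theta_P.\]
By Proposition \ref{prop:congruence}, $\br{a,\theta_{pQ}}=\sum_Pa_{pP}\br{\theta_P,\theta_Q}^p$.
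Hence $\Psi\br{a,\theta_{pQ}}=\br{\Psi a,\theta_Q}$, and $\Psi(J)\subset J$.

Let $\Sigma$ be the set of $Q$ such that $a_Q\ne0$ for some $a\in J$.
Take such $Q$ and $a$, and let $m=\ord_\tau a_Q$.
We have $Q\ne0$, because $a_0=\br{a,\theta_0}=0$.
Put
\[b=a\,\theta_{(p^e-1)Q}\in J\]
for a large $e$.
Modulo $\tau^{m+1}$, this product involves only finitely many terms $a_P\theta_P$ and classes $\gamma$, independently of $e$.
Proposition \ref{prop:straight} and Lemma \ref{lem:classzero} therefore give
\[b_{p^eQ}\equiv a_Q,\qquad b_{p^eQ'}\equiv0\ \text{ for }Q'\ne Q\pmod{\tau^{m+1}}.\]
It follows that $\tau^{-1}\Psi^e(\tau^{p^e-m}b)$ lies in $J$, and is congruent modulo $\tau$ to a nonzero multiple of $\theta_Q$.

So $J$ is contained in the closed span of $\{\theta_Q\}_{Q\in\Sigma}$, and surjects onto it modulo $\tau$.
By completeness the two are equal.

Suppose that $\theta_Q\in J$, and let $P$ be reduced with $S_P=S_Q$.
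For large $e$ there is a $Q'$ with the same center and with weights $p^ew(P)-w(Q)$.
By Lemma \ref{lem:classzero}, $\theta_{p^eP}$ occurs in $\theta_Q\theta_{Q'}\in J$.
So $\theta_{p^eP}\in J$, and $\theta_P=\Psi^e\theta_{p^eP}\in J$.
Then $\Delta$ maps to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:star}, it suffices to work under $(*)$.
The converse was proved in Section \ref{sec:existence}.

Call $p$ \emph{good} if $\Delta\not\equiv0\pmod p$; this excludes finitely many primes.
Let $\kappa$ be an algebraic closure of the fraction field of $\mathbb F_p[N_1(Y,\bbZ)]$, with the tautological $c$.
Then $\hR/p\hR\to\kappa\ps\tau$ and $\hA/p\hA\to\hA_c$ are injective.
By Proposition \ref{prop:radical}, the bilinear form on $\hA/p\hA$ is non-degenerate for good $p$.
A nonzero element of $\hA$ is nonzero modulo some good prime, so the bilinear form on $\hA$ is non-degenerate as well.
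Inserting copies of $\theta_0$ gives the same for all $n\ge2$.
This proves (1) and the first half of (3).

By Corollaries \ref{cor:count} and \ref{cor:collision},
\[\br{a_1a_2,b}=\br{a_1,a_2,b},\qquad\br{(a_1a_2)a_3,b}=\br{a_1,a_2,a_3,b},\qquad\br{a\theta_0,b}=\br{a,b}.\]
The forms are symmetric, so non-degeneracy shows that the product is commutative and associative with unit $\theta_0$.
Iterating Corollary \ref{cor:collision} gives $\br{a_1,\dots,a_n}=\br{a_1\cdots a_n}=\Trace(a_1\cdots a_n)$.
Any product as in (2) satisfies the first displayed identity, which determines it.
This proves (2).

Finally, compute $\eta(P,\dots,P,Q,\beta)$, with $p$ copies of $P$, by Corollary \ref{cor:count}.
We place the contacts $P$ at the $p$-th roots of unity, $Q$ at $\infty$, and the point mapping to $u$ at $0$.
The group $\mu_p$ acts on the resulting set of curves by rescaling $z$, and its fixed points are the curves $g(z^p)$.
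So
\[\eta(P,\dots,P,Q,\beta)\equiv\eta(P,Q/p,\beta/p)\equiv\eta(pP,Q,\beta)\pmod p,\]
using Proposition \ref{prop:congruence}.
Thus $\theta_P^p-\theta_{pP}$ lies in the radical modulo $p$, which is zero for good $p$.
\end{proof}

\section{Geometry of the mirror family}\label{sec:family}

In this last section $U$ is an affine log Calabi-Yau variety.
The operator $\theta_P\mapsto\theta_{P/p}$ becomes a Frobenius splitting of the fibers, and non-degeneracy turns into strong $F$-regularity.

\begin{proof}[Proof of Theorem \ref{thm:affine}]
By \cite[Lemma 19.2]{KY}, $Y$ is dominated by an snc compactification $Y'$ whose boundary is the support of an effective ample divisor.
Admissible curves depend only on $U$, so the Frobenius forms of $Y$ are obtained from those of $Y'$ by pushing curve classes forward.
If the theorem holds for $Y'$, then the base change of its algebra to $R$ has the trace property for $Y$.
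By non-degeneracy, its product is \eqref{eq:product}.
The element $\Delta$ for $Y'$ has nonzero image, by positivity.
So we may assume that $D$ is the support of an ample divisor $L=\sum l_iD_i$ with $l_i>0$.

Put $|P|=\sum l_iw_i(P)$.
By \eqref{eq:weights}, each term of \eqref{eq:product} satisfies
\[|P_1|+|P_2|=|Q|+L\cdot\gamma.\]
So the sum is finite, and $A$ is a subalgebra.
Suppose that $w_i(Q)\ge2$.
Let $P_1$ be the valuation of $D_i$, and let $P_2$ have center $S_Q$ and weights $w(Q)-w(P_1)$.
By Lemma \ref{lem:classzero}, $\theta_{P_1}\theta_{P_2}-\theta_Q$ involves only $\theta_{Q'}$ with $|Q'|<|Q|$.
By induction, the $\theta_P$ with $P$ reduced generate $A$, which proves (1).

The algebra $A$ is free over $R$, hence flat.
The argument just given shows that each fiber, filtered by $|\cdot|$, has a finitely generated associated graded ring.
The number of $P$ with $|P|\le m$ grows like $m^{\dim\Sk(U)}$.
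This gives the dimension of the fibers.

Let $p$ be good.
Write $A/pA=A'\oplus A''$, where $A'$ is spanned by the $\theta_{pP}$ and $A''$ by the other theta functions.
By Theorem \ref{thm:main}(3), $A'$ is a subring.
By Proposition \ref{prop:congruence} and non-degeneracy, $A''$ is the orthogonal complement of $A'$, so it is an $A'$-module.
Hence, on the fiber over any perfect field of characteristic $p$, the map
\[\Psi\Big(\sum a_P\theta_P\Big)=\sum a_{pP}^{1/p}\theta_P\]
satisfies $\Psi(1)=1$ and $\Psi(a^pb)=a\Psi(b)$.
It is a Frobenius splitting.

Now let $c\colon N_1(Y,\bbZ)\to\kappa^*$ satisfy $\Delta(c)\ne0$, with $\kappa$ perfect of characteristic $p$.
Then $p$ is good.
The pairing of $\theta_P$ and $\theta_Q$ in $\hA_c$ is $\tau^{|P|+|Q|}$ times their pairing in the fiber $A_c=A\otimes_R\kappa$.
If $\sum a_P\theta_P$ is in the radical of $A_c$, then $\sum a_P\tau^{m-|P|}\theta_P$ is in the radical of $\hA_c$ for large $m$.
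So Proposition \ref{prop:radical} shows that the form on $A_c$ is non-degenerate.

Given $0\ne a\in A_c$, choose $b$ with $\Trace(ab)=1$.
Since $ab$ is a finite combination of theta functions, $\Psi^e(ab)=1$ for large $e$.
If $aa'=0$, then $a'=\Psi^e(a'^{p^e}ab)=0$, so $A_c$ is a domain.
The maps $x\mapsto\Psi^e(bx)$ show that it is strongly $F$-regular.
In particular it is normal, Cohen-Macaulay and $F$-rational \cite{HH}.

Finally, take a homomorphism from $R$ to a field of characteristic zero.
The nonzero images of the monomials generate a finitely generated group.
So the homomorphism factors through a finitely generated subring, over which $A$ gives a flat model of the fiber.
After inverting the primes that are not good, all closed fibers of this model are Frobenius split.
So the original fiber is Du Bois, by \cite{Sc}.
In the situation of (3), we also invert the images of $\Delta$ and of the monomials.
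Then all closed fibers are geometrically integral and strongly $F$-regular.
So the original fiber is geometrically integral, and it has rational singularities by \cite{Sm}.
In particular it is normal and Cohen-Macaulay.
\end{proof}

\begin{example}\label{ex:hypersurface}
Let $D=\{G=0\}\subset\bbP^d$ be a smooth hypersurface of degree $d+1$, with $d\ge2$.
Then $\Sk(U,\bbZ)=\bbN\nu$, and $A=\bbZ[t][\theta_\nu]$, where $t$ is the monomial of a line.
Choose coordinates for $u$ with $G(u)=1$, and put $n=(d+1)m$.
An admissible curve of degree $m$ with simple contact at $x_1,\dots,x_n$ is a vector of polynomials $f=uz^m+\cdots$ satisfying $G(f)=\prod(z-x_j)$.
By Lemma \ref{lem:frame}(3), the equation $G(f)=z^n$ has only the solution $uz^m$.
So the weighted B\'ezout theorem applies, and gives
\[\Trace\big(\theta_\nu^{(d+1)m}\big)=\frac{((d+1)m)!}{(m!)^{d+1}}\,t^m.\]
The other powers of $\theta_\nu$ have trace zero.
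For $m\ge1$ these coefficients are divisible by $(d+1)!$.
Thus the Frobenius form is non-degenerate over $\bbZ$, but $\theta_\nu$ lies in its radical modulo every prime $p\le d+1$.
\end{example}

\end{document}
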